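\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}\quad}

\title{The lifespan of a Burgers vortex in a biaxial strain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
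\begin{abstract}
For the Navier--Stokes equations, we study a columnar vortex in a uniform strain with two positive principal rates.
Such a strain disperses a weak vortex exponentially fast, but Moffatt, Kida, and Ohkitani predicted in 1994 that a strong vortex survives in it for a long time.
We prove this prediction and determine the lifespan on the exponential scale.
For every nonnegative Schwartz initial profile and large circulation Reynolds number \(\alpha\), the normalized vorticity relaxes to the Gaussian Burgers profile and stays close to a translate of it until time \(e^{(\Lambda-o(1))\alpha}\).
After time \(e^{(\Lambda+o(1))\alpha}\), it is uniformly small.
The constant \(\Lambda>0\) depends only on the strain and is given by a least action problem.
The core is controlled by an energy deficit, in whose time derivative the work of the strain cancels at leading order.
The leakage from the core is then estimated by large deviations.
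\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and setting}
The basic model of a vortex tube in a turbulent flow is the Burgers vortex \cite{Bu}, in which stretching by a uniform strain balances diffusion.
If the viscosity and the rate of strain along the tube are normalized to \(1\), the principal rates of the strain are \(-\mu_1\), \(\mu_2\), and \(1\), where
\[
\mu_1:=\frac{\lambda+1}2,\qquad \mu_2:=\frac{\lambda-1}2,\qquad\lambda\geq0 .
\]
For \(\lambda<1\), both directions transverse to the tube are compressed, and a steady vortex exists for every circulation \cite{GW2,Ma1,Ma2}.

For \(\lambda>1\), the strain is \emph{biaxial}: one transverse direction is stretched as well.
Two positive rates are the more frequent case in simulations of turbulence \cite{AKKG}.
Nothing then confines the vorticity at large distances, and the maximum of a solution of the linear equation decays like \(e^{-\mu_2t}\).
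Nevertheless, Moffatt, Kida, and Ohkitani \cite{MKO} found by formal asymptotics that a vortex with large circulation keeps the Gaussian profile of the axisymmetric Burgers vortex and survives for a long time.
The loss of vorticity from the core is expected to be exponentially weak \cite{MKO,PP}.
We know of no rigorous result on this prediction.
The existing theory concerns \(\lambda<1\) and relies on the confinement provided by the strain.

Our first aim is to prove that the vortex survives for an exponentially long time.
Our second aim is to find the exponent and to show that the vortex is then destroyed.

We fix \(\lambda>1\) throughout.
Let \(A:=\operatorname{diag}(-\mu_1,\mu_2)\), \(x^\perp:=(-x_2,x_1)\), and \(K(x):=x^\perp/(2\pi|x|^2)\) for \(x\in\R^2\).
The velocity \((Ax+\alpha K*f,\ x_3)\) solves the three-dimensional Navier--Stokes equations, with vorticity \(\alpha f(t,x)\mathbf e_3\), if
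\begin{equation}\label{eq:main}
\partial_tf+\dv\bigl((\alpha K*f+Ax)f\bigr)=\Delta f,\qquad f|_{t=0}=f_0 .
\end{equation}
We take \(f_0\geq0\) with \(\int f_0=1\), so that \(\alpha\) is the circulation Reynolds number.
The Burgers profile is
\[
G(x):=\frac1{4\pi}e^{-|x|^2/4}.
\]

At distances of order \(\sqrt\alpha\), a concentrated vortex acts as a point vortex, and the velocity in the variable \(y=x/\sqrt\alpha\) becomes
\[
B(y):=K(y)+Ay .
\]
This field has exactly two zeros \(\pm y_*\), and \(|y_*|^2=1/(\pi\sqrt{\lambda^2-1})\).
A \emph{path} is a piecewise \(C^1\) curve \(\gamma:[0,T]\to\R^2\setminus\{0\}\), with \(T\geq0\) arbitrary, and its \emph{action} is \(\frac14\int_0^T|\dot\gamma-B(\gamma)|^2dt\).
We set
\begin{equation}\label{eq:Lambda}
\Lambda:=\lim_{\delta\searrow0}\ \inf\Bigl\{\frac14\int_0^T|\dot\gamma-B(\gamma)|^2\,dt:\ |\gamma(0)|\leq\delta,\ \gamma(T)=y_*\Bigr\}.
\end{equation}
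This number depends only on \(\lambda\), and \(1/(320\lambda)\leq\Lambda<\infty\) by Lemma~\ref{lem:action}.

\subsection{Main result}
\begin{mainthm}\label{thm:main}
There is an absolute constant \(\beta>0\) with the following property.
Let \(\lambda>1\), and let \(f_0\) be a nonnegative Schwartz function with \(\int f_0=1\).
Then there is \(C=C(\lambda,f_0)\) such that, for every \(\eta\in(0,\Lambda)\) and every \(\alpha\geq\alpha_0(\lambda,f_0,\eta)\), the solution of \eqref{eq:main} satisfies the following.
\begin{enumerate}
\item[(i)] There is a \(C^1\) curve \(a(t)\) such that, for \(0\leq t\leq e^{(\Lambda-\eta)\alpha}\),
\[
\|f(t)-G(\cdot-a(t))\|_{L^1}\leq C\bigl((1+t)^{-\beta}+\alpha^{-\beta}\bigr),\qquad|\dot a(t)-Aa(t)|\leq C\alpha^{-2}.
\]
\item[(ii)] For every \(t\geq e^{(\Lambda+\eta)\alpha}\), we have \(\|f(t)\|_{L^\infty}\leq\eta\).
\end{enumerate}
\end{mainthm}

\begin{remark}[The lifespan]
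For circulation \(\Gamma\), viscosity \(\nu\), and axial rate of strain \(\gamma_0\), the theorem says that the vortex lives for a time
\[
\gamma_0^{-1}\exp\bigl((\Lambda+o(1))\,\Gamma/\nu\bigr)\qquad\text{as }\Gamma/\nu\to\infty .
\]
By (ii), the vortex is destroyed at this time, and it does not form again elsewhere.
\end{remark}

\begin{remark}[The initial data]
The profile \(f_0\) need not be symmetric or close to \(G\), and it may consist of several vortices.
The theorem is restricted to vorticity that has one sign and is independent of \(x_3\).
We have not tried to optimize \(\beta\), and the proof gives a very small value.
\end{remark}

\subsection{Related work}
\emph{Burgers vortices.}
For \(\lambda=0\), every integrable solution converges to a multiple of \(G\) \cite{GW1}, and the vortex is also stable under three-dimensional perturbations \cite{GM1}.
Steady vortices with \(0<\lambda<1\) were computed in \cite{RS,PP}.
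Gallay and Wayne \cite{GW2} constructed them for small \(\lambda\) and proved their local stability, uniformly in \(\alpha\).
Maekawa \cite{Ma1,Ma2} extended the existence theory to all \(\lambda<1\).
See \cite{GM2} for a survey.

\emph{Concentrated viscous vortices.}
Without axial stretching, Gallay \cite{Ga} showed that interacting vortices keep Gaussian cores on bounded time intervals at large Reynolds number.
Times of the order of a power of the Reynolds number were reached for a ring \cite{GS}, a dipole \cite{DG}, and vortex crystals \cite{DD}.
These works construct accurate approximate solutions and control the error with Arnold's quadratic forms.
Our proof uses no approximate solution.

\emph{Energy deficits.}
Min \cite{Mi} controls the head-on approach of two inviscid Lamb dipoles by the gap between the energy and its maximal value.
This gap is not conserved, but its derivative is given by an exact formula in which the leading terms cancel.
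We take this strategy from \cite{Mi}.
As there, the vortex is followed by a localized center, an idea of Jeong, Yao, and Zhou \cite{JYZ}.

\emph{Other tools.}
The comparison of rearrangements in Lemma~\ref{lem:comp} goes back to \cite{ALT} and was applied to the vorticity equation in \cite{GGL}.
The use of entropy follows \cite{GW1}, and the estimate of high moments adapts the symmetrization of \cite{ISG}.
The constant \(\Lambda\) is a quasipotential in the sense of Freidlin and Wentzell \cite{FW}, and our use of subsolutions follows \cite{EI,IS}.
Exit problems for diffusions that interact with their own law were studied in \cite{HIP} for confining drifts.

\subsection{Notation}
\begin{itemize}
\item \emph{Functionals.} For a probability density \(h\) on \(\R^2\), we set
\begin{gather*}
E[h]:=-\iint\log|x-y|\,h(x)h(y),\qquad J[h]:=\int x_1x_2h,\qquad M_p[h]:=\int|x|^ph,\\
Z[h]:=\int G^2-\int h^2,\qquad S[h]:=\int G\log G-\int h\log h,\qquad I[h]:=4\int|\nabla\sqrt h|^2 .
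\end{gather*}
Note that \(\int G^2=1/(8\pi)\) and \(M_2[G]=4\).
\item \emph{Regions.} We write \(r_0:=\alpha^{1/3}\), \(R:=\alpha^{2/5}\), and
\[
\cC:=\{|x|\leq2r_0\},\qquad\cT:=\{|x|\geq R,\ |x_2|\leq\alpha^3\},\qquad\cF:=\{|x_2|\geq4\alpha^3\}.
\]
These are the central, transit, and far regions.
\item \emph{Cutoffs.} We fix a smooth radial function \(\chi_0\) with \(0\leq\chi_0\leq1\), equal to \(1\) for \(|x|\leq1\) and to \(0\) for \(|x|\geq2\). We set \(\chi:=\chi_0(\cdot/R)\).
\item \emph{Constants.} The constants \(c\), \(C\) and those in \(\lesssim\) and \(O(\cdot)\) may depend on \(\lambda\), \(f_0\), and a threshold \(m_0\in(0,\frac12]\) introduced below. They never depend on \(\alpha\) or on time. We always take \(\alpha\) large after all other parameters have been fixed. We write \(O(\alpha^{-\infty})\) for a quantity that is \(O(\alpha^{-k})\) for every \(k\).
\end{itemize}

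\subsection{Key ingredients of the proof}
\emph{The energy deficit.}
Up to an error that decays like \(e^{-t}\), the solution is less concentrated than \(G\).
Among such densities, \(G\) maximizes both the energy and the enstrophy.
The strain changes the energy at a rate of order \(\lambda\), which is not small.
The following formula shows that a correction of size \(\lambda/\alpha\) cancels this contribution.

\begin{proposition}\label{prop:deficit}
Let \(f\) solve \eqref{eq:main}, and set \(\cD:=E[G]-E[f]+\frac{2\pi\lambda}{\alpha}J[f]\). Then
\begin{equation}\label{eq:deficit}
\dot\cD=-4\pi Z[f]-\frac{2\pi\lambda}{\alpha}J[f].
\end{equation}
\end{proposition}

The first term in \eqref{eq:deficit} is essentially nonpositive.
The second is small, but the time interval is exponentially long, so we also need the deficit to decay.
We show that if \(Z\) is small on a time interval, then the logarithmic Sobolev inequality is almost an equality there.
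Its quadratic stability then forces the solution to be close to \(G\).
Since the escaped vorticity makes the moments of \(f\) unbounded, we apply this argument to the core only.

\emph{The velocity outside the core.}
A bound on the deficit implies that most of the circulation lies in one disk of bounded radius.
The fast rotation around this disk averages out the stretching by the strain.
This bounds the moments of the core, and it follows that the velocity outside the core is that of a point vortex in the strain, up to a bounded error.

\emph{Leakage.}
We view \(f(t)\) as the law of a diffusing particle.
In the variable \(y\), the particle follows \(B\) with a noise of size \(\alpha^{-1/2}\), so it escapes at the rate \(e^{-(\Lambda+o(1))\alpha}\).
The escaped vorticity is carried away exponentially fast and no longer affects the core.

Section~\ref{sec:prelim} collects preliminary estimates and proves Proposition~\ref{prop:deficit}.
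Section~\ref{sec:flow} studies the field \(B\).
Sections~\ref{sec:core} and~\ref{sec:particle} treat the core and the leakage under bootstrap assumptions, and Section~\ref{sec:proof} closes the bootstrap.
Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Solutions and comparison with the Gaussian}
Equation \eqref{eq:main} has a unique global solution that is smooth in time with values in the Schwartz class, and this solution is positive for \(t>0\).
This follows as for the planar vorticity equation.
Indeed, the substitution \(x=e^{tA}\xi\) removes the unbounded drift, the mass is conserved, and \(\|f(t)\|_{L^\infty}\leq e^t\|f_0\|_{L^\infty}\).
We often use the bound
\begin{equation}\label{eq:BS}
\|K*q\|_{L^\infty}\lesssim\bigl(\|q\|_{L^1}\|q\|_{L^\infty}\bigr)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:comp}
Let \(v\) be smooth, with \(\dv v=-1\) and \(\nabla v\) bounded on bounded time intervals.
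Let \(q\) solve \(\partial_tq+\dv(vq)=\Delta q\) for \(t>t_0\), starting from a probability measure.
Then, for every measurable set \(U\),
\begin{equation}\label{eq:comp}
\int_Uq(t)\leq1-\exp\Bigl(-\frac{|U|}{4\pi(1-e^{-(t-t_0)})}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Let \(U^*\) be the centered disk of area \(|U|\).
For radial nonincreasing \(\bar q\), write \(q\prec\bar q\) if \(\int_Uq\leq\int_{U^*}\bar q\) for all \(U\).
This relation is preserved when \(q\) is transported by \(v\) and \(\bar q\) by \(-x/2\), since both flows multiply areas by the same factor.
It is also preserved by the heat flow, because the Riesz rearrangement inequality \cite{LL} and the layer cake formula give
\[
\int_Ue^{s\Delta}q\leq\int q^*\,e^{s\Delta}\mathbf1_{U^*}\leq\int\bar q\,e^{s\Delta}\mathbf1_{U^*}.
\]
Here \(q^*\) is the radial nonincreasing rearrangement.
Moreover, \(e^{s\Delta}q(t_0)\prec e^{s\Delta}\delta_0\) by superposition.
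The scheme that alternates heat steps and transport steps converges weakly to the solution.
Hence \(q(t)\prec\bar q(t)\), where \(\bar q\) is the solution with drift \(-x/2\) and datum \(\delta_0\).
This is the Gaussian \((4\pi\sigma)^{-1}e^{-|x|^2/4\sigma}\) with \(\sigma=1-e^{-(t-t_0)}\), which gives \eqref{eq:comp}.
\end{proof}

In particular, \(\|q(t)\|_{L^\infty}\leq1\) for \(t\geq t_0+1\). Thus
\begin{equation}\label{eq:Linf}
\sup_{t\geq0}\|f(t)\|_{L^\infty}\leq N_0:=\max\{1,e\|f_0\|_{L^\infty}\}.
\end{equation}

\subsection{The moving frame and the particle}
Fix \(m_0\in(0,\frac12]\). We define the center by the differential equation
\begin{equation}\label{eq:center}
\dot a=Aa+b,\qquad b(t):=\frac\lambda{m_0}\int x\,\chi(x)^2f(t,x+a(t))\,dx,\qquad a(0)=\int xf_0 .
\end{equation}
It has a global solution, and \(|b|\lesssim R\).
The function \(F(t,x):=f(t,x+a(t))\) solves
\begin{equation}\label{eq:F}
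\partial_tF+\dv(vF)=\Delta F,\qquad v:=\alpha K*F+Ax-b .
\end{equation}
By \eqref{eq:BS} and \eqref{eq:Linf},
\begin{equation}\label{eq:crude}
|v(t,x)-Ax|\lesssim\alpha\qquad\text{for all }t,x .
\end{equation}
Let \(X_t=(X^1_t,X^2_t)\) solve \(dX_t=v(t,X_t)\,dt+\sqrt2\,dW_t\), where \(W\) is a planar Brownian motion and \(X_0\) has density \(F(0)\).
Then \(X\) is a strong Markov process and \(X_t\) has density \(F(t)\).
We write \(\PP_{s,x}\) for the law of the process started at \(x\) at time \(s\).
Since \(F(0)\) is a fixed Schwartz function, \(\PP(X_0\notin\cC)=O(\alpha^{-\infty})\).

\begin{lemma}\label{lem:crude}
The following hold.
\begin{enumerate}
\item[(i)] If \(|x_2|\geq\alpha^2\), then, with \(\PP_{s,x}\)-probability at least \(1-e^{-c\alpha^2}\),
\[
|X^2_t|\geq\tfrac12e^{\mu_2(t-s)}|x_2|\qquad\text{for all }t\geq s .
\]
The same holds for the difference of two independent copies of \(X\).
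\item[(ii)] For every \(t\geq0\), \(\PP(|X_0|\leq\alpha,\ |X^1_t|>\alpha^2)\leq e^{-c\alpha^2}\).
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:crude}, \(e^{-\mu_2(t-s)}X^2_t-x_2\) is the sum of a term \(O(\alpha)\) and a continuous martingale with bounded quadratic variation.
This martingale ever exceeds \(\alpha\) in absolute value with probability at most \(e^{-c\alpha^2}\).
The argument for a difference is the same.
Similarly, \(X^1_t-e^{-\mu_1t}X^1_0\) is the sum of a term \(O(\alpha)\) and a centered Gaussian variable of bounded variance.
\end{proof}

\subsection{Energy, enstrophy, and entropy}
\begin{proof}[Proof of Proposition~\ref{prop:deficit}]
Let \(h\) be a Schwartz probability density, let \(\kappa>0\), and set
\[
\cL\varphi:=(\kappa K*h+Ax)\cdot\nabla\varphi+\Delta\varphi,\qquad Q:=\iint\frac{(x_1-y_1)^2-(x_2-y_2)^2}{|x-y|^2}h(x)h(y).
\]
For \(\varphi=-2\log|\cdot|*h\), we have \((K*h)\cdot\nabla\varphi=0\) and \(\Delta\varphi=-4\pi h\).
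Moreover,
\[
Az\cdot z=-\tfrac12|z|^2-\tfrac\lambda2(z_1^2-z_2^2),\qquad K(z)\cdot(z_2,z_1)=\frac{z_1^2-z_2^2}{2\pi|z|^2}.
\]
Symmetrizing the double integrals in \(x\) and \(y\), we obtain
\begin{equation}\label{eq:two}
\int h\,\cL(-2\log|\cdot|*h)=4\pi Z[h]+\frac\lambda2Q,\qquad\int h\,\cL(x_1x_2)=\frac\kappa{4\pi}Q-J[h].
\end{equation}
For \(h=f(t)\) and \(\kappa=\alpha\), the left-hand sides are the derivatives of \(E[f]\) and \(J[f]\).
The terms containing \(Q\) cancel in \(\dot\cD\).
\end{proof}

We use the stability theorem for the logarithmic Sobolev inequality from \cite{DEFFL}.
It states that, for \(d\gamma=e^{-\pi|x|^2}dx\), an absolute constant \(c>0\), and all \(u\in H^1(\gamma)\),
\[
\int|\nabla u|^2d\gamma-\pi\int u^2\log\frac{u^2}{\|u\|_{L^2(\gamma)}^2}\,d\gamma\geq c\inf_{k\in\R,\ z\in\R^2}\int(u-ke^{z\cdot x})^2d\gamma .
\]
We apply it to \(u=\sqrt{h/G}\) after a dilation.
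The left-hand side becomes a multiple of \(I[h]-1+S[h]\), and the right-hand side controls the squared \(L^2\) distance from \(\sqrt h\) to the translates of \(\sqrt G\).
Hence
\begin{equation}\label{eq:LSI}
I[h]-1+S[h]\geq c\inf_z\|h-G(\cdot-z)\|_{L^1}^2 .
\end{equation}

\begin{lemma}\label{lem:static}
Let \(N\geq1\), \(M_*>0\), and \(0<\eps\leq1\). Let \(h\) be a probability density with \(\sqrt h\in H^1\), such that
\[
h\leq N,\qquad M_2[h]\leq M_*,\qquad\Bigl|\int xh\Bigr|\leq\eps,\qquad\int_Uh\leq1-e^{-|U|/4\pi}+\eps\quad\text{for all }U .
\]
Set \(d:=\|h-G\|_{L^1}\). Then, with \(C_*\) depending only on \(N\) and \(M_*\),
\begin{enumerate}
\item[(i)] \(Z[h]\geq-2N\eps\), \(\ S[h]\geq-C_*\eps^{1/3}\), and \(|S[h]|\leq C_*(|Z[h]|+\eps)^{1/3}\);
\item[(ii)] \(-C_*\eps^{1/2}\leq E[G]-E[h]\leq C_*d^{1/2}\);
\item[(iii)] \(d^4\leq C_*(I[h]-1+S[h]+\eps)\);
\item[(iv)] \(d^2\leq\frac12(M_2[h]-4)-2S[h]\).
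\end{enumerate}
\end{lemma}
\begin{proof}
\step{Proof of (i).}
Let
\[
\Phi(k):=\int(G-k)_+-\int(h-k)_+=\int\min\{h,k\}-\int\min\{G,k\}.
\]
Since \(\int(h-k)_+=\sup_U\int_U(h-k)\), we have \(\Phi\geq-\eps\).
The bound \(\int\min\{h,k\}\leq\pi r^2k+M_*r^{-2}\), valid for all \(r\), gives \(|\Phi(k)|\leq C_*\sqrt k\).
Furthermore,
\[
Z[h]=2\int_0^N\Phi(k)\,dk,\qquad S[h]=\int_0^N\Phi(k)\frac{dk}k .
\]
Thus \(Z[h]\geq-2N\eps\) and \(\int_0^N|\Phi|\leq|Z[h]|+2N\eps\).
Splitting the integral for \(S[h]\) at \(k=\eps^{2/3}\) gives the lower bound, and splitting it at \(k=(|Z[h]|+\eps)^{2/3}\) gives the bound for \(|S[h]|\).

\step{Proof of (ii).}
We have \(|\log|\cdot|*(h+G)|(x)\leq C_*(1+|x|)\). Hence
\[
|E[G]-E[h]|\leq C_*\int(1+|x|)|h-G|\leq C_*d^{1/2}.
\]
Let \(w(r)\) and \(w_G(r)=1-e^{-r^2/4}\) be the masses of \(h^*\) and \(G\) in \(\{|x|<r\}\).
The mean of \(\log|x-y|\) over circles is \(\log\max\{|x|,|y|\}\), so the Riesz inequality gives
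\[
E[h]-E[G]\leq E[h^*]-E[G]=\int_0^\infty(w^2-w_G^2)\frac{dr}r .
\]
Since \(w^2-w_G^2\leq2\min\{\eps,\pi Nr^2,e^{-r^2/4}\}\), the last integral is at most \(C_*\eps^{1/2}\).

\step{Proof of (iii) and (iv).}
If \(\delta:=\|h-G(\cdot-z)\|_{L^1}\), then comparing first moments gives
\[
|z|\leq\eps+\delta^{1/2}(M_*+4+|z|^2)^{1/2}.
\]
For \(\delta\leq\frac14\), this implies \(d\leq C_*(\delta^{1/2}+\eps)\), and for larger \(\delta\) the same bound is trivial.
Now (iii) follows from \eqref{eq:LSI}.
Item (iv) is Pinsker's inequality, because \(\int h\log(h/G)=\frac14(M_2[h]-4)-S[h]\).
\end{proof}

\subsection{Symmetrized kernels}
For \(\varphi\in C^2\), set \(k_\varphi(x,y):=K(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\). Then
\begin{equation}\label{eq:sym}
\int h\,(K*h)\cdot\nabla\varphi=\frac12\iint k_\varphi(x,y)h(x)h(y).
\end{equation}

\begin{lemma}\label{lem:kernel}
The following hold.
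\begin{enumerate}
\item[(i)] If \(p\geq2\) and \(|\nabla^j\varphi(x)|\leq C_1|x|^{p+2-j}\) for \(j=1,2\), then
\[
|k_\varphi(x,y)-K(x)\cdot\nabla\varphi(x)-K(y)\cdot\nabla\varphi(y)|\leq C_pC_1|x||y|(|x|+|y|)^{p-2}.
\]
\item[(ii)] If \(\varphi=|x|^2\), then \(k_\varphi=0\). If \(\varphi=|x|^p\) with \(p\geq6\), then
\[
\Bigl|k_\varphi(x,y)-\frac p{2\pi}(x^\perp\cdot y)(|x|^{p-4}-|y|^{p-4})\Bigr|\leq C_p|x|^2|y|^2(|x|+|y|)^{p-6}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry, assume \(|y|\leq|x|\).
If \(|y|\geq|x|/2\), each term obeys the stated bound, since \(|k_\varphi|\) is bounded by the supremum of \(|\nabla^2\varphi|\) on the segment from \(x\) to \(y\).
Let \(|y|\leq|x|/2\).
Then (i) follows from \(|K(x-y)-K(x)|\lesssim|y||x|^{-2}\) and \(|K(x-y)|\lesssim|x|^{-1}\).
For (ii), we have
\[
k_\varphi(x,y)=\frac p{2\pi}(x^\perp\cdot y)\frac{|x|^{p-2}-|y|^{p-2}}{|x-y|^2},
\]
and \(|x-y|^{-2}=|x|^{-2}+O(|y||x|^{-3})\).
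\end{proof}

\section{The point vortex in the strain}\label{sec:flow}
Set \(\rho(y):=|y|e^{\pi\lambda y_1y_2}\).
Then \(B(y)+y/2=\frac1{2\pi}\nabla^\perp\log\rho\), so \(B\cdot\nabla\rho^2=-(1+2\pi\lambda y_1y_2)\rho^2\).
In the disk \(D_0:=\{|y|^2<1/(2\pi\lambda)\}\), it follows that
\begin{equation}\label{eq:rho}
e^{-1/2}|y|^2\leq\rho^2\leq e^{1/2}|y|^2,\qquad B\cdot\nabla\rho^2\leq-\tfrac12\rho^2,\qquad|\nabla\rho^2|^2\leq15\rho^2 .
\end{equation}
For \(0<\delta\leq\delta_1:=\frac12(2\pi\lambda)^{-1/2}\), let \(N_\delta:=\{y\in D_0:\rho(y)<\delta\}\).
Its boundary is a closed streamline of \(B+y/2\).
We also set \(L:=4+4(1+\mu_1)/\mu_2\). Then
\begin{equation}\label{eq:L}
y_1B_1\leq-\tfrac12\mu_1y_1^2\quad\text{if }|y_1|\geq L,\qquad y_2B_2\geq\tfrac12\mu_2y_2^2\quad\text{if }|y_2|\geq L .
\end{equation}
We call \(y\neq0\) \emph{trapped} if its trajectory under \(B\) enters \(N_{\delta_1}\), and \emph{escaping} if it enters \(\{|y_2|>L\}\).
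By \eqref{eq:rho}, trapped trajectories tend to \(0\).
The sets of trapped and of escaping points are open and disjoint.

\begin{lemma}\label{lem:portrait}
The trajectory of a point \(y\neq0\) that is neither trapped nor escaping accumulates at \(y_*\) or \(-y_*\).
The points \(\pm y_*\) are limits of escaping points.
\end{lemma}
\begin{proof}
By \eqref{eq:L}, such a trajectory stays in a compact subset of \(\R^2\setminus\{0\}\).
There is no periodic orbit, because the flux of \(B\) through a simple closed curve avoiding \(0\) is minus the enclosed area.
The first assertion now follows from the Poincar\'e--Bendixson theorem.

In terms of \(s=|y|^2\) and the polar angle \(\theta\), the flow reads
\[
\dot s=-s(1+\lambda\cos2\theta),\qquad\dot\theta=\frac1{2\pi s}+\frac\lambda2\sin2\theta .
\]
One zero of \(B\) is \((s_*,\theta_*)\), where \(\theta_*\in(\frac\pi2,\frac{3\pi}4)\), \(\cos2\theta_*=-1/\lambda\), and \(s_*=1/(\pi\sqrt{\lambda^2-1})\).
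The other is its negative.
In the region \(\Sigma:=\{s>s_*,\ \pi-\theta_*<\theta<\theta_*\}\), we have \(\dot s>0\).
For \(s>s_*\), we have \(\dot\theta<0\) on \(\theta=\theta_*\) and \(\dot\theta>0\) on \(\theta=\pi-\theta_*\).
Thus \(\Sigma\) is forward invariant, and its trajectories approach neither \(0\) nor \(\pm y_*\).
Hence all points of \(\Sigma\) are escaping.
Since \((s_*,\theta_*)\in\partial\Sigma\) and \(B\) is odd, the second assertion follows.
\end{proof}

\begin{lemma}\label{lem:action}
We have \(1/(320\lambda)\leq\Lambda<\infty\). Moreover, the following hold for every \(\eta\in(0,\Lambda)\).
\begin{enumerate}
\item[(i)] From every \(y\neq0\), a path of action less than \(\eta\) leads into \(N_{\delta_1/2}\cup\{|y_2|>L\}\).
\item[(ii)] If \(\delta\) is small, then from every \(y\in\partial N_\delta\), a path of action less than \(\Lambda+\eta\) leads into \(\{|y_2|>L\}\).
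\item[(iii)] There are a bounded open set \(\Omega\ni0\), a function \(U\) smooth near \(\overline\Omega\), and \(c_\eta>0\) such that \(U\geq\Lambda-\eta\) on \(\partial\Omega\) and, on \(\overline\Omega\setminus\{0\}\),
\[
c_\eta|y|^2\leq U\leq c_\eta^{-1}|y|^2,\qquad|\nabla U|\leq c_\eta^{-1}|y|,\qquad|\nabla U|^2+B\cdot\nabla U\leq-c_\eta|y|^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write \(H(y,p):=|p|^2+B(y)\cdot p\).
Since \(\frac14|\dot\gamma-B|^2\geq\dot\gamma\cdot p-H(\gamma,p)\), the action of a path is at least the increment of any function \(u\) with \(H(y,\nabla u)\leq0\) along it.
By \eqref{eq:rho}, this applies to \(u=\rho^2/30\) in \(D_0\).
As \(y_*\notin D_0\), we obtain \(\Lambda\geq e^{-1/2}/(60\pi\lambda)\geq1/(320\lambda)\).
Along \(\dot\gamma=B(\gamma)+\gamma\), the function \(\rho^2\) grows at least like \(e^{t/2}\) in \(D_0\).
Such a path leads from \(\partial N_\delta\) to \(\partial N_{\delta_1}\) with action bounded independently of \(\delta\), so \(\Lambda<\infty\).

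Let \(\cV_\delta(y)\) be the infimum of the action over the paths from \(\overline{N_\delta}\) to \(y\), and set \(\cV_\delta(0):=0\).
This function is even, and \(\cV_\delta(y_*)\nearrow\Lambda\) as \(\delta\searrow0\).
Away from \(0\), a short segment traversed at unit speed has action bounded by a multiple of its length.
Hence \(\cV_\delta\) is locally Lipschitz.

\step{Proof of (i) and (ii).}
Trajectories of \(B\) have zero action.
For (i), we follow the trajectory of \(y\).
If it accumulates at \(\pm y_*\), we pass to an escaping point along a short segment, using Lemma~\ref{lem:portrait}.
For (ii), take a nearly optimal path from \(\partial N_\delta\) to \(y_*\).
Its starting point is reached from \(y\) along the flow of \(B+y/2\), with action \(O(\delta^4)\).
From \(y_*\), we continue to a nearby escaping point and follow its trajectory.

\step{Proof of (iii).}
Fix \(\delta\) with \(\cV_\delta(y_*)>\Lambda-\eta/2\), and let \(\Omega:=\{\cV_\delta<\Lambda-\eta/2\}\).
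A path from \(\overline{N_\delta}\) to a point that is not trapped contains, by connectedness, a point that is neither trapped nor escaping.
By Lemma~\ref{lem:portrait}, its action is at least \(\cV_\delta(y_*)\).
Thus every point of \(\overline\Omega\setminus\{0\}\) is trapped, and \(|y_2|\leq L\) on \(\Omega\).
By \eqref{eq:L}, \(u=\mu_1y_1^2/4\) satisfies \(H(y,\nabla u)\leq0\) for \(|y_1|\geq L\), so \(\Omega\) is bounded.

At a point of differentiability, extending paths with a constant velocity \(q\) gives \(q\cdot\nabla\cV_\delta\leq\frac14|q-B|^2\).
The choice \(q=B+2\nabla\cV_\delta\) shows that \(H(y,\nabla\cV_\delta)\leq0\) almost everywhere.
Let \(\cV\) be a mollification of \(\cV_\delta\) at a small scale \(\sigma\).
Then \(\cV=0\) on \(N_{\delta/2}\), and Jensen's inequality gives \(H(y,\nabla\cV)\leq C_\delta\sigma\) on \(\overline\Omega\).

Next choose a smooth positive function \(j\) on \(\R^2\setminus\{0\}\) that equals \(-B\cdot\nabla\rho^2\) in \(N_{\delta_1}\).
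For trapped \(y\), let \(\Pi(y)\) be the integral of \(j\) over the forward trajectory of \(y\).
Then \(\Pi\) is smooth and positive, \(\Pi=\rho^2\) near \(0\), and \(B\cdot\nabla\Pi=-j\).
For small \(\kappa>0\), we therefore have \(H(y,\kappa\nabla\Pi)\leq-c'|y|^2\) on \(\overline\Omega\setminus\{0\}\) with some \(c'>0\).
Set \(U:=(1-\epsilon)\cV+\epsilon\kappa\Pi\), choosing first \(\epsilon\) and then \(\sigma\) small.
The convexity of \(H\) in \(p\) gives the last inequality in (iii), and the other properties follow from the construction.
\end{proof}

\section{The energy deficit of the core}\label{sec:core}
We define the core, its mass, its profile, and the mass in transit by
\[
g:=\chi^2F,\qquad m(t):=\int g,\qquad h:=\frac gm,\qquad n(t):=\int_{\cT}F .
\]
We write \(M_p(t)\), \(Z(t)\), and \(S(t)\) for the functionals of \(h(t)\), and we set
\[
d(t):=\|h(t)-G\|_{L^1},\qquad\varpi(t):=(1+t)^{-1}+\alpha^{-1/2}.
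\]
The bootstrap assumptions on an interval \([0,T]\) are
\begin{itemize}
\item[(B1)] \(n(t)\leq\alpha^{-10}\);
\item[(B2)] \(m(t)\geq m_0\);
\item[(B3)] \(M_2(t)\leq M_*\).
\end{itemize}

\begin{proposition}\label{prop:core}
There is \(M_*=M_*(\lambda,f_0,m_0)\) such that, for large \(\alpha\), {\rm(B3)} holds strictly at \(t=0\) and the following is true.
If {\rm(B1)--(B3)} hold on \([0,T]\), then, for \(t\in[0,T]\),
\begin{enumerate}
\item[(i)] \(M_2(t)\leq M_*/2\);
\item[(ii)] \(d(t)\lesssim\varpi(t)^{1/1728}\), provided that \(t\leq T-1\);
\item[(iii)] \(|\dot m|\lesssim\alpha^{-9}\), \(|b|\lesssim\alpha^{-2}\), and
\begin{equation}\label{eq:far}
v(t,x)=\alpha m(t)K(x)+Ax+O(1)\qquad\text{for }|x|\geq2r_0,\ |x_2|\leq\alpha^3/2 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The constant \(M_*\) is chosen in Step~4.
Until then, we mark dependence on it by writing \(C_*\), \(\lesssim_*\), and \(O_*\).

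\step{Step 1. The equation for the core.}
The derivatives of \(\chi\) are supported in \(\cT\).
By \eqref{eq:F} and \eqref{eq:crude}, for smooth \(\varphi\),
\[
\frac d{dt}\int\varphi g=\int(v\cdot\nabla\varphi+\Delta\varphi)g+O(\alpha^{-9}\|\varphi\|_R),\qquad\|\varphi\|_R:=\sup_{|x|\leq2R}(|\varphi|+|\nabla\varphi|).
\]
In particular, \(|\dot m|\lesssim\alpha^{-9}\).
The function \(F-g\) has mass at most \(\alpha^{-10}\) in \(\{|x_2|\leq\alpha^3\}\).
Hence \eqref{eq:BS} gives \(|\alpha K*(F-g)|\lesssim\alpha^{-2}\) on \(\{|x|\leq2R\}\).
Since \(\int g\,K*g=0\), the vector \(P:=\int xg=m_0b/\lambda\) satisfies
\[
\dot P=\Bigl(A-\frac{\lambda m}{m_0}\Bigr)P+O(\alpha^{-2}),\qquad P(0)=O(\alpha^{-\infty}).
\]
By (B2), the eigenvalues of the diagonal matrix in brackets are at most \(\mu_2-\lambda\leq-1\).
Therefore \(|b|+|\int xh|\lesssim\alpha^{-2}\), and
\begin{equation}\label{eq:h}
\frac d{dt}\int\varphi h=\int h\,\cL\varphi+O\Bigl(\alpha^{-2}\int|\nabla\varphi|h+\alpha^{-9}\|\varphi\|_R\Bigr),
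\end{equation}
where \(\cL\varphi:=(\alpha mK*h+Ax)\cdot\nabla\varphi+\Delta\varphi\).

\step{Step 2. Comparison with the Gaussian.}
Let \(t_0:=(t-\alpha)_+\).
Split \(F(t)\) into the solutions of the linear equation \eqref{eq:F} with data \(g(t_0)\) and \(F(t_0)-g(t_0)\).
By (B1) and Lemma~\ref{lem:crude}(i), the second one has mass \(O(\alpha^{-10})\) in \(\{|x|\leq2R\}\).
To the first one we apply Lemma~\ref{lem:comp}, noting that \(m(t_0)=m(t)+O(\alpha^{-8})\).
Since \(e^{-u}-e^{-u/\sigma}\lesssim1-\sigma\) for \(u\geq0\) and \(0<\sigma\leq1\), the density \(h(t)\) satisfies the hypotheses of Lemma~\ref{lem:static} with
\[
N=N_0/m_0,\qquad\eps(t):=\min\{1,\ C(e^{-t}+\alpha^{-1})\}.
\]

\step{Step 3. Decay of the deficit.}
Set
\[
\cD(t):=E[G]-E[h]+\frac{2\pi\lambda}{\alpha m}J[h].
\]
By \eqref{eq:h} and \eqref{eq:two} with \(\kappa=\alpha m\), the terms containing \(Q\) cancel as in Proposition~\ref{prop:deficit}.
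We obtain \(\dot\cD=-4\pi Z+O_*(\alpha^{-1})\).
Since \(Z\geq-2N\eps\), it follows that, for \(0\leq t_1\leq t_2\leq T\),
\begin{equation}\label{eq:mono}
\cD(t_2)+\int_{t_1}^{t_2}(|Z|+\eps)\,dt\leq\cD(t_1)+Ce^{-t_1}+C_*\frac{t_2-t_1}\alpha .
\end{equation}
Moreover, Lemma~\ref{lem:static}(ii) gives
\begin{equation}\label{eq:Dbounds}
-C_*\eps^{1/2}\leq\cD\leq C_*(d^{1/2}+\alpha^{-1}).
\end{equation}

We next use the entropy. Since \(\dv v=-1\),
\[
\frac d{dt}\int\chi^2F\log F=-\int\chi^2\frac{|\nabla F|^2}F+m+\int(v\cdot\nabla\chi^2+\Delta\chi^2)F\log F .
\]
The last term is \(O(\alpha R\sqrt n)=O(\alpha^{-3})\), because \(F|\log F|\lesssim\sqrt F\).
An integration by parts gives
\[
\int\chi^2\frac{|\nabla F|^2}F=mI[h]+4\int F\chi\Delta\chi .
\]
Thus \(\widetilde S:=\int G\log G+\log m-m^{-1}\int\chi^2F\log F\) satisfies
\[
\widetilde S=S+O(\alpha^{-10}),\qquad\frac d{dt}\widetilde S=I[h]-1+O(\alpha^{-3}).
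\]
We multiply Lemma~\ref{lem:static}(iii) by a fixed nonnegative bump function supported in \([t,t+3]\) and equal to \(1\) on \([t+1,t+2]\).
Integrating by parts in time and using Lemma~\ref{lem:static}(i), we find
\begin{equation}\label{eq:avg}
\int_{t+1}^{t+2}d^4\lesssim_*\Bigl(\int_t^{t+3}(|Z|+\eps)\Bigr)^{1/3}\qquad(0\leq t\leq T-3).
\end{equation}

Now let \(12\leq t\leq T\) and \(l:=\min\{t/2,\sqrt\alpha\}\), so that \(1/l\) is comparable to \(\varpi(t)\).
By \eqref{eq:mono} and \eqref{eq:Dbounds}, the integral of \(|Z|+\eps\) over \([t-l,t]\) is \(O_*(1)\).
It is therefore \(O_*(1/l)\) on some subinterval of length \(3\).
By \eqref{eq:avg}, there is \(t'\in[t-l,t]\) with \(d(t')\lesssim_*l^{-1/12}\), and then \(\cD(t')\lesssim_*l^{-1/24}\).
Applying \eqref{eq:mono} on \([t',t]\) gives
\begin{equation}\label{eq:Ddecay}
\cD(t)\lesssim_*\varpi(t)^{1/24}\qquad(12\leq t\leq T).
\end{equation}
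We insert this in \eqref{eq:mono} on \([t,t+3]\) and use \eqref{eq:Dbounds} and \eqref{eq:avg} again. The result is
\begin{equation}\label{eq:davg}
\int_{t+1}^{t+2}d\lesssim_*\varpi(t)^{1/288}\qquad(12\leq t\leq T-3).
\end{equation}
Finally, we use \eqref{eq:mono} with \(t_1=0\) for \(t\leq\sqrt\alpha\), and \eqref{eq:Ddecay} for \(t\geq\sqrt\alpha\).
For large \(\alpha\), this gives
\begin{equation}\label{eq:Elow}
E[h(t)]\geq-C\quad\text{on }[0,T],\qquad\text{with \(C\) independent of }M_* .
\end{equation}

\step{Step 4. The second moment.}
For a constant \(R_1\geq1\), set
\[
\varphi:=\bigl(1-\chi_0(x/R_1)\bigr)|x|^2x_1x_2,\qquad\widetilde M_2:=M_2+\frac{2\pi\lambda}{\alpha m}\int\varphi h .
\]
Since \(|x|^2\leq4\alpha^{4/5}\) on the support of \(h\), we have \(\widetilde M_2=M_2+O_*(\alpha^{-1/5})\).
Observe that
\[
Ax\cdot\nabla|x|^2=-|x|^2+\lambda(x_2^2-x_1^2),\qquad2\pi K\cdot\nabla\varphi=\bigl(1-\chi_0(x/R_1)\bigr)(x_1^2-x_2^2).
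\]
Lemma~\ref{lem:kernel}(i) applies to \(\varphi\) with \(p=2\), uniformly in \(R_1\), and its left-hand side vanishes if \(|x|,|y|<R_1\).
Hence \eqref{eq:h}, \eqref{eq:sym}, and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:M2}
\frac d{dt}\widetilde M_2+\widetilde M_2\leq4+\lambda\int\chi_0\Bigl(\frac x{R_1}\Bigr)(x_2^2-x_1^2)h+CM_*\Bigl(\int_{|x|\geq R_1}h\Bigr)^{1/2}+C_*\alpha^{-1/5}.
\end{equation}

By \eqref{eq:Elow} and \(h\leq N\), we have \(\iint\log_+|x-y|\,h(x)h(y)\leq C_2\), with \(C_2\) independent of \(M_*\).
Let \(0<\kappa\leq\frac12\) and \(r_\kappa:=e^{C_2/\kappa}\).
At each time, there is then a point \(z\) such that \(h\) has mass at most \(\kappa\) outside \(\{|x-z|<r_\kappa\}\).
Since \(|\int xh|\leq1\), we have \((1-\kappa)|z|\leq r_\kappa+1+\sqrt{\kappa M_*}\).
Thus \(h\) has mass at most \(\kappa\) in \(\{|x|\geq R_1\}\) for the choice \(R_1:=2\sqrt{\kappa M_*}+5r_\kappa\).
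With this choice, \eqref{eq:M2} yields
\[
M_2(t)\leq M_2(0)+5+4\lambda\bigl(8\kappa M_*+50r_\kappa^2\bigr)+C\sqrt\kappa\,M_* .
\]
Here \(M_2(0)\lesssim1\).
We fix \(\kappa\) with \(32\lambda\kappa+C\sqrt\kappa\leq\frac14\), and then fix \(M_*\) so large that the remaining terms are at most \(M_*/4\).
This proves (i).

\step{Step 5. Closeness at every time.}
Since \(G\) is radial, the second term on the right of \eqref{eq:M2} is at most \(4\lambda R_1^2d\).
The third is \(O(1/R_1)\) by Chebyshev's inequality.
For \(28\leq t\leq T-1\), we integrate \eqref{eq:M2} over \([t/2,t]\) with \(R_1:=\varpi(t)^{-1/864}\).
By \eqref{eq:davg},
\[
M_2(t)-4\lesssim e^{-t/2}+R_1^2\varpi(t)^{1/288}+R_1^{-1}+\alpha^{-1/5}\lesssim\varpi(t)^{1/864}.
\]
Lemma~\ref{lem:static}(i) and (iv) now give (ii). For \(t\leq28\), the estimate is trivial.

\step{Step 6. The velocity outside the core.}
Let \(p=24\) and
\[
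\widetilde M_p:=M_p+\frac{\pi\lambda p}{\alpha m}\int|x|^px_1x_2\,h=\bigl(1+O(\alpha^{-1/5})\bigr)M_p .
\]
We differentiate using \eqref{eq:h} and \eqref{eq:sym}. We have
\[
Ax\cdot\nabla|x|^p=-\frac p2|x|^p+\frac{\lambda p}2|x|^{p-2}(x_2^2-x_1^2).
\]
The last term is canceled by \(\pi\lambda p\,K\cdot\nabla(|x|^px_1x_2)\), and by Lemma~\ref{lem:kernel}(i), the remaining nonlinear contribution of the correction is \(O(M_1M_{p-1})\).
By Lemma~\ref{lem:kernel}(ii), the nonlinear contribution of \(|x|^p\) is at most \(C\alpha(M_2M_{p-4}+|\int xh|M_{p-3})\).
Since \(\alpha^{-9}R^p\leq\alpha\), we obtain
\[
\frac d{dt}\widetilde M_p\leq-\frac p2M_p+C\bigl(\alpha^{-1/5}M_p+M_{p-1}+\alpha M_{p-4}+\alpha\bigr)\leq-\widetilde M_p+C\alpha^{p/4}.
\]
The last step uses \(M_q\leq M_p^{q/p}\) and Young's inequality.
Hence \(M_{24}\lesssim\alpha^6\).
Together with (B1), this shows that \(F\) has mass \(O(\alpha^{-2})\) in \(\{|x|>r_0,\ |x_2|\leq\alpha^3\}\).

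Let \(x\) be as in \eqref{eq:far}.
By \eqref{eq:BS}, the mass just mentioned contributes \(O(1)\) to \(\alpha K*F(x)\).
The mass in \(\{|x_2|>\alpha^3\}\) contributes \(O(\alpha^{-2})\).
The restriction of \(F\) to \(\{|x|\leq r_0\}\) has mass \(m+O(\alpha^{-2})\), first moment \(O(R\alpha^{-2})\), and second moment \(O(1)\).
By Taylor's formula, it contributes \(\alpha mK(x)+O(1+\alpha|x|^{-3})\).
Since \(|x|^3\geq\alpha\), this proves \eqref{eq:far}.
\end{proof}

\section{Leakage from the core}\label{sec:particle}
\begin{proposition}\label{prop:particle}
Let \(\eta\in(0,\Lambda)\), let \(\alpha\) be large, and assume {\rm(B1)--(B3)} on \([0,T]\).
\begin{enumerate}
\item[(i)] If \(x\in\cC\), \(s\leq t\leq T\), and \(m\geq m_1\geq m_0\) on \([s,t]\), then
\[
\PP_{s,x}(|X_t|\geq R)\leq e^{-\alpha^{3/4}}+(1+t-s)e^{-m_1(\Lambda-\eta)\alpha}.
\]
\item[(ii)] If \(|x_1|\leq\alpha^2\) and \(s+\alpha\leq T\), then \(X\) visits \(\cC\cup\cF\) during \([s,s+\alpha]\) with \(\PP_{s,x}\)-probability at least \(e^{-\eta\alpha}\).
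\item[(iii)] If \(x\in\cC\) and \(s+\alpha\leq T\), then \(X\) visits \(\cF\) during \([s,s+\alpha]\) with \(\PP_{s,x}\)-probability at least \(e^{-(\Lambda+\eta)\alpha}\).
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, constants may also depend on \(\eta\). Set \(\ell(t):=\sqrt{\alpha m(t)}\).

\step{Proof of (i).}
Take \(\Omega\) and \(U\) from Lemma~\ref{lem:action}(iii), with \(\eta/2\) in place of \(\eta\). Set
\[
y:=x/\ell(t),\qquad w(t,x):=e^{\alpha m_1U(y)}.
\]
If \(y\in\Omega\) and \(x\notin\cC\), then \(|y|\geq\alpha^{-1/6}\), and Proposition~\ref{prop:core}(iii) gives
\[
(\partial_t+v\cdot\nabla+\Delta)w=\alpha m_1w\Bigl(B\cdot\nabla U+\frac{m_1}m|\nabla U|^2+O(\alpha^{-1/2}|y|+\alpha^{-1})\Bigr)\leq-w .
\]
On \(\cC\), both \(w\) and \((\partial_t+v\cdot\nabla+\Delta)w\) are at most \(e^{C\alpha^{2/3}}\), by \eqref{eq:crude} and \(U\lesssim|y|^2\).
Let \(\tau\) be the first time at which \(X_t/\ell(t)\notin\Omega\).
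It\^o's formula, applied to \(e^tw\) and to \(w\), gives
\[
\EE_{s,x}\bigl[w(t,X_t)\mathbf1_{t<\tau}\bigr]\leq e^{C\alpha^{2/3}},\qquad\EE_{s,x}\bigl[w(t\wedge\tau,X_{t\wedge\tau})\bigr]\leq(1+t-s)e^{C\alpha^{2/3}}.
\]
We have \(w\geq e^{c\alpha^{4/5}}\) where \(|x|\geq R\), and \(w\geq e^{m_1(\Lambda-\eta/2)\alpha}\) at time \(\tau\).
Markov's inequality proves (i).

\step{Proof of (ii) and (iii).}
We now freeze \(\ell:=\ell(s)\) and set \(Y:=X/\ell\).
By Proposition~\ref{prop:core}(iii), on \([s,s+\alpha]\),
\begin{equation}\label{eq:Y}
dY=\bigl(B(Y)+O(\alpha^{-1/2})\bigr)dt+\sqrt2\,\ell^{-1}dW\qquad\text{while }X\notin\cC,\ |X^2|\leq\alpha^3/2 .
\end{equation}
We prove four facts about the process started at any time in \([s,s+\alpha/2]\).

(a) \emph{Following a path.}
Let \(\mathcal K\subset\R^2\setminus\{0\}\) be compact, let \(\mathcal O\) be open, and suppose that a path of action less than \(I_0\) leads from each point of \(\mathcal K\) into \(\mathcal O\).
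Then \(Y\) goes from any point of \(\mathcal K\) into \(\mathcal O\) in time \(O(1)\), with probability at least \(e^{-I_0\alpha}\).

Indeed, let \(\gamma\) be one of these paths, and set \(\xi(t):=\int_0^t(\dot\gamma-B(\gamma))\).
By \eqref{eq:Y} and Gr\"onwall's inequality, there is \(\kappa>0\) with the following property.
If \(Y\) starts within \(\kappa\) of \(\gamma(0)\), and the increments of \(\sqrt2\,\ell^{-1}W\) from the starting time stay within \(\kappa\) of \(\xi\), then \(Y\) reaches \(\mathcal O\).
By Schilder's theorem \cite[Ch.~3]{FW}, the latter event has probability at least \(\exp(-\ell^2(\frac14\int|\dot\xi|^2+o(1)))\).
Since \(\ell^2\leq\alpha\) and finitely many paths suffice to cover \(\mathcal K\), the claim follows.

(b) \emph{Leaving.}
From \(\{|y_2|\geq L\}\), the particle reaches \(\cF\) in time \(O(\log\alpha)\), with probability at least \(\frac12\).

Indeed, with probability \(1-o(1)\), the noise term in \eqref{eq:Y} has increments at most \(1\) over a time \(\sqrt\alpha\).
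Let \(\widehat Y\) be \(Y\) minus this term.
While \(|Y|\geq1\) and \(|X^2|\leq\alpha^2\), we then have \(|\frac d{dt}\widehat Y-A\widehat Y|\leq1+\mu_1\).
By the choice of \(L\), \(|\widehat Y^2|\) grows at least at the exponential rate \(\mu_2/2\) until \(|X^2|\geq\alpha^2\).
From there, Lemma~\ref{lem:crude}(i) applies.

(c) \emph{Approaching.}
From \(\{|x_1|\leq\alpha^2\}\), the particle reaches \(\{|y_1|\leq L\}\cup\{|y_2|\geq L\}\) in time \(O(\log\alpha)\), with probability at least \(\frac12\).

Indeed, on the event used in (b), \(|\widehat Y^1|\) decays at least at the exponential rate \(\mu_1/2\) until this set is reached.

(d) \emph{Returning.}
From \(N_{\delta_1/2}\), the particle reaches \(\cC\) in time \(\sqrt\alpha\), with probability at least \(\frac12\).

Indeed, by \eqref{eq:rho} and \eqref{eq:Y}, \(e^{t/4}\rho(Y_t)^2\) is a supermartingale until \(X\) reaches \(\cC\) or \(Y\) reaches \(\partial N_{\delta_1}\).
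The second event occurs first with probability at most \(\frac14\).
Neither occurs within time \(\sqrt\alpha\) with probability at most \(C\alpha^{1/3}e^{-\sqrt\alpha/4}\).

To prove (ii), we first use (c).
If the particle is then in \([-L,L]^2\setminus N_{\delta_1/2}\), we use (a) together with Lemma~\ref{lem:action}(i) for \(\eta/2\).
We finish with (b) or (d).
By the strong Markov property, the total probability is at least \(\frac14e^{-\eta\alpha/2}\).

To prove (iii), fix a small \(\delta\).
Lemma~\ref{lem:comp}, applied to a disk of radius \(2\delta\ell\), gives
\[
\PP_{s,x}\bigl(|Y_{s+1}|\geq2\delta\bigr)\geq e^{-2\delta^2\alpha}.
\]
On this event, \(Y\) has crossed \(\partial N_\delta\).
We then use (a) together with Lemma~\ref{lem:action}(ii) for \(\eta/2\), and finally (b).
The total probability is at least \(\frac12e^{-(\Lambda+\eta/2+2\delta^2)\alpha}\).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
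Fix \(m_0\in(0,\frac12]\), and let \(M_*\) be as in Proposition~\ref{prop:core}.
For large \(\alpha\), (B1)--(B3) hold strictly at \(t=0\).
Let \(T_*\) be the supremum of the times \(T\) such that they hold on \([0,T]\).

\step{Step 1. Closing {\rm(B1)}.}
Let \(t\leq T_*\) be finite, and set
\[
\eta_1:=m_0\Lambda/10,\qquad T_1:=e^{2\eta_1\alpha},\qquad t_0:=(t-T_1)_+ .
\]
Let \(\tau\) be the first time from \(t_0\) on at which \(X\in\cC\cup\cF\).
If \(t_0=0\), then \(\PP(\tau>t)\leq\PP(X_0\notin\cC)=O(\alpha^{-\infty})\).
Otherwise, we divide \([t_0,t]\) into intervals of length \(\alpha\).
We apply Lemma~\ref{lem:crude}(ii) at their left endpoints and Proposition~\ref{prop:particle}(ii) on each of them. This gives
\[
\PP(\tau>t)\leq\PP(|X_0|>\alpha)+T_1e^{-c\alpha^2}+(1-e^{-\eta_1\alpha})^{\lfloor T_1/\alpha\rfloor}=O(\alpha^{-\infty}).
\]
On \(\{\tau\leq t\}\), we use the strong Markov property.
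If \(X_\tau\in\cF\), then \(X_t\in\cT\) has conditional probability at most \(e^{-c\alpha^2}\), by Lemma~\ref{lem:crude}(i).
If \(X_\tau\in\cC\), Proposition~\ref{prop:particle}(i), with \(m_1=m_0\) and \(\eta=\Lambda/2\), bounds it by
\[
e^{-\alpha^{3/4}}+(1+T_1)e^{-m_0\Lambda\alpha/2}=O(\alpha^{-\infty}).
\]
Hence \(n(t)\leq\frac12\alpha^{-10}\).
Proposition~\ref{prop:core}(i) improves (B3) in the same way.
By continuity,
\begin{equation}\label{eq:alt}
T_*=\infty\qquad\text{or}\qquad m(T_*)=m_0 .
\end{equation}

\step{Step 2. Proof of (i).}
Take \(m_0=\frac12\).
Choose \(\eta'\in(0,\min\{\frac12,\Lambda\})\) with \((1-\eta')(\Lambda-\eta')>\Lambda-\eta/2\).
Let \(T'\) be the first time at which \(m=1-\eta'\). By \eqref{eq:alt}, \(T'\leq T_*\).
For \(t\leq\min\{T',e^{(\Lambda-\eta)\alpha}+1\}\), Proposition~\ref{prop:particle}(i), with \(s=0\) and \(m_1=1-\eta'\), gives
\[
1-m(t)\leq\PP(|X_t|\geq R)\leq\PP(X_0\notin\cC)+e^{-\alpha^{3/4}}+3e^{-\eta\alpha/2}\leq\alpha^{-1}.
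\]
Therefore \(T'>e^{(\Lambda-\eta)\alpha}+1\).
Since \(\|F-h\|_{L^1}\leq2(1-m)\), assertion (i) follows from Proposition~\ref{prop:core}(ii) and (iii), with \(\beta=1/3456\).

\step{Step 3. The core loses its circulation.}
For (ii), take \(m_0:=\min\{\frac12,\eta^2/8\}\).
We combine Proposition~\ref{prop:particle}(ii) and (iii), with \(\eta/4\) in place of \(\eta\).
Within \([0,T_*]\), a particle with \(|x_1|\leq\alpha^2\) then reaches \(\cF\) in time \(2\alpha\) with probability at least \(e^{-(\Lambda+\eta/2)\alpha}\).

Suppose that \(T_*\geq T_2:=e^{(\Lambda+3\eta/4)\alpha}\).
As in Step~1, the probability that \(X\) avoids \(\cF\) during \([0,T_2]\) is at most
\[
\PP(|X_0|>\alpha)+T_2e^{-c\alpha^2}+\bigl(1-e^{-(\Lambda+\eta/2)\alpha}\bigr)^{\lfloor T_2/2\alpha\rfloor}=o(1).
\]
By Lemma~\ref{lem:crude}(i), \(m(T_2)=o(1)\), contradicting (B2).
Hence \(T_*<T_2\), and \(m(T_*)=m_0\) by \eqref{eq:alt}.
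Together with (B1), this gives
\begin{equation}\label{eq:gone}
\PP\bigl(|X^2_{T_*}|>\alpha^3\bigr)\geq1-m_0-\alpha^{-10}.
\end{equation}

\step{Step 4. The vortex does not form again.}
Let \(\widehat X\) be an independent copy of \(X\), and let \(\tau\) be the first time at which \(|X^2|=\alpha^3/2\).
By \eqref{eq:gone}, \(\PP(\tau\leq T_*)\geq1-m_0-o(1)\).
By independence and (B1),
\[
\PP(\tau\leq T_*,\ \widehat X_\tau\in\cT)\leq\alpha^{-10}.
\]
If \(\widehat X_\tau\notin\cT\), then \(|\widehat X_\tau|<R\) or \(|\widehat X^2_\tau|>\alpha^3\).
In both cases, \(|X^2_\tau-\widehat X^2_\tau|\geq\alpha^3/4\).
Lemma~\ref{lem:crude}(i) for the difference now shows that
\[
\PP\bigl(|X^2_t-\widehat X^2_t|<\alpha^3/8\bigr)\leq m_0+o(1)\leq2m_0\qquad\text{for all }t\geq T_* .
\]
Consequently, for \(t\geq T_*\), the density \(F(t)\) has mass at most \(\sqrt{2m_0}\leq\eta/2\) in every disk of radius \(\alpha^2\).

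Fix \(t\geq T_*\) and \(x\in\R^2\).
Write \(F(t)=F_1+F_2\), where \(F_1\) is the restriction of \(F(t)\) to the disk of radius \(\alpha^2\) centered at \(e^{-A}x\).
We evolve both parts by the linear equation \eqref{eq:F} up to time \(t+1\).
By Lemma~\ref{lem:comp}, the first part is then bounded by \(\eta/2\).
By the Feynman--Kac formula, the second part at \(x\) equals \(e\,\EE[F_2(\xi_1)]\), where
\[
d\xi_s=-v(t+1-s,\xi_s)\,ds+\sqrt2\,dW_s,\qquad\xi_0=x .
\]
By \eqref{eq:crude}, \(\xi_1\) lies in the disk above with probability \(1-o(1)\), uniformly in \(t\) and \(x\).
With \eqref{eq:Linf}, we conclude that \(F(t+1,x)\leq\eta/2+o(1)\leq\eta\).
Since \(T_*+1\leq e^{(\Lambda+\eta)\alpha}\), this proves (ii).
\qed

\section{Open questions}\label{sec:open}
\emph{1. The shape of the core.}
The expansion in \cite{MKO} predicts that the core differs from \(G\) by an elliptical correction of order \(1/\alpha\).
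It would be interesting to justify this expansion throughout the lifespan.

\emph{2. The prefactor.}
We determine only the logarithm of the lifespan.
A law of Eyring--Kramers type would also describe how the circulation decreases near the end.

\emph{3. More general perturbations.}
The comparison with the Gaussian uses the sign of the vorticity and its independence of \(x_3\).
We do not know whether the lifespan remains exponentially long without either assumption.

\end{document}
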